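# Optimal transport in the plane in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that planar optimal transport can be solved in time almost linear in the number of points and polylogarithmic in the accuracy. This holds for the semi-discrete problem with quadratic cost, and for semialgebraic costs satisfying the strong Ma–Trudinger–Wang condition, including the far-field reflector cost. It also holds for the discrete problem with Euclidean or quadratic cost. For quadratic cost and integer data we compute an exact optimum. The previous exponents were at least 3 for the semi-discrete problem, 2 for the discrete problem, and 3/2 for matching. We also obtain new bounds in every fixed dimension.

## 1. Introduction

Let $\mu$ and $\nu=\sum_{j=1}^K\nu_j\delta_{y_j}$ be probability measures, with the $y_j$ distinct, and let $c$ be a cost. Write $\mathrm{OT}(c)$ for the minimum of $\int c\,d\pi$ over transport plans $\pi$ from $\mu$ to $\nu$. A plan is *$\varepsilon$-optimal* if it costs at most $\mathrm{OT}(c)+\varepsilon$. Weights $\psi\in\mathbb R^K$ define functions and *Laguerre cells*
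$$f_j=c(\cdot,y_j)-\psi_j,\qquad V_j=\{x: f_j(x)=\min_i f_i(x)\}.$$

In the *semi-discrete problem*, $\mu$ is absolutely continuous. There are two standard tasks.

* **(A)** Find an $\varepsilon$-optimal plan.
* **(B)** Find weights with $|\mu(V_j)-\nu_j|\le\varepsilon$ for every $j$.

In the *discrete problem*, both measures have finite support, with $n$ points in total.

### Previous results

**Semi-discrete transport.** Following Oliker–Prussner [OP] and Caffarelli–Kochengin–Oliker [CKO], Kitagawa [Ki] solved (B) in $O(K^4/\varepsilon)$ coordinate steps under the strong Ma–Trudinger–Wang (MTW) condition. He noted that this does not bound the actual computational complexity. A bound of $O(K^3/\varepsilon)$ steps appears in [MT]. The damped Newton method converges linearly, at a rate that depends on the target [KMT].

Agarwal, Raghvendra, Shirzadian and Yao solved (A) in time $K^{O(d)}\log(1/\varepsilon)$ in $\mathbb R^d$ [ARSY1]. For quadratic cost in the plane they obtained $O(K^4\log K\log(1/\varepsilon))$ [ARSY2]. General cutting-plane methods [LSW], applied to the dual problem, need about $K$ Laguerre diagrams and $K^3$ further operations, up to logarithmic factors.

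**Discrete transport.** With general masses, the best high-accuracy bounds are essentially quadratic, even in the plane [AFPVX, CKL]. For unit masses at planar integer points, Sharathkumar and Agarwal [SA] obtained the exponent $3/2$ for quadratic cost, and Sharathkumar [Sh] did so for Euclidean cost. See [PO] for a recent account. The exponent $3/2$ is also the one obtained for quadratic cost between histograms on a full planar grid [JP]. Known near-linear algorithms, such as [FL], depend polynomially on $1/\varepsilon$.

### New results

The dimension $d\ge2$ is fixed, and $0<\varepsilon<1/2$. We write $O^*(T)$ for a bound $O(T^{1+\delta}L^{O(1)})$ that can be achieved for every fixed $\delta>0$. Here $L$ is a logarithmic parameter specified in each statement.

**Theorem 1 (discrete, quadratic cost).** Consider $n$ points of $\mathbb Z^d$ with integer supplies and demands of equal total. Suppose that coordinates and masses are bounded by $U$ in absolute value, and put $L=\log(nU)$. An exactly optimal integral plan for $c=|x-y|^2$ can be computed deterministically in time
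$$O^*\big(n^{2-2/(\lceil d/2\rceil+1)}\big).$$
This is $O^*(n)$ in the plane and $O^*(n^{4/3})$ for $d=3,4$.

For the semi-discrete problem we assume, as in [ARSY1], an oracle that returns in unit time the $\mu$-mass of a semialgebraic set of bounded complexity. For task (A), put $L=\log(K/\varepsilon)$. For task (B), assume that the density of $\mu$ is at most $\rho$ and that $|y_i-y_j|\ge\sigma$ for $i\neq j$, and put $L=\log(K(1+\rho/\sigma)/\varepsilon)$. We need no lower bound on the density and no connectedness of its support.

**Theorem 2 (semi-discrete, quadratic cost).** For measures on $[0,1]^d$ and $c=|x-y|^2$, tasks (A) and (B) can be solved deterministically in time $O^*(K^{\lceil d/2\rceil})$. In the plane this is $O^*(K)$.

The quantity $K^{\lceil d/2\rceil}$ is the worst-case size of a single Laguerre diagram. In Theorem 2 the oracle is called only on convex polytopes with $O(1)$ facets.

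**Theorem 3 (discrete, Euclidean cost).** For $n$ points in $[0,1]^2$ with arbitrary masses and $c=|x-y|$, an $\varepsilon$-optimal plan can be computed deterministically in time $O^*(n)$, where $L=\log(n/\varepsilon)$. In $[0,1]^d$ the time is $O^*(n^{2-2/(\lfloor d/2\rfloor+2)})$.

The last theorem concerns the setting of [Ki] in dimension two. Fix compact sets $\Omega,\bar\Omega\subset\mathbb R^2$ and a cost $c$ of class $C^4$ near $\Omega\times\bar\Omega$. Assume the following on $\Omega\times\bar\Omega$.

* **(M1)** The matrix $\nabla^2_{xy}c$ is invertible. The maps $y\mapsto-\nabla_xc(x,y)$ and $x\mapsto-\nabla_yc(x,y)$ are injective and have convex images.
* **(M2)** (Strong MTW.) Let $y(x,p)$ be the inverse of the first map. There is $\delta_0>0$ such that, for all $v\perp w$, the second derivative of $p\mapsto\nabla^2_{xx}c(x,y(x,p))(v,v)$ in direction $w$ is at most $-\delta_0|v|^2|w|^2$.
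* **(M3)** The sets $\Omega,\bar\Omega$ are semialgebraic, and so is $c$ or $e^c$.

**Theorem 4 (MTW costs).** Assume (M1)–(M3). Let $\mu$ and $\nu$ be supported in fixed compact subsets $\Omega_0$ and $\bar\Omega_0$ of the interiors of $\Omega$ and $\bar\Omega$. Then tasks (A) and (B) can be solved in expected time $O^*(K)$.

An example is the far-field reflector cost $-\log(1-\langle x,y\rangle)$ on two disjoint closed spherical caps, written in stereographic charts. It satisfies (M2) [Lo2]. The maps in (M1) are stereographic projections up to sign, so their images are discs.

**Model.** We use the real RAM. In Theorems 3 and 4 it can find roots of polynomials of bounded degree. It also evaluates $\exp$ and $\log$ when $e^c$ is the semialgebraic function. Theorem 1 uses only rational numbers with $L^{O(1)}$ bits, so it also bounds bit complexity.

### Method

Given feasible dual potentials, consider the slack $s=c-\phi-\psi\ge0$. Solving the transport problem for a constant-factor approximation of $s$ reduces the duality gap by a constant factor. Our main step shows that $s$, although it is not a metric, always has such an approximation by distances in a small directed network. The construction depends on the nonnegativity of $s$.

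Several ingredients are classical.

* Refinement of reduced costs is the principle of cost scaling [GT, ARSY1].
* Compression of bicliques is due to Feder and Motwani [FM]. It is combined with fast flow algorithms in [CCCK].
* The sampling recursion is Clarkson's [Cl].
* The differential identity in Section 7 refines the Kim–McCann proof [KM] of Loeper's maximum principle [Lo1]. Related quantitative estimates appear in [GK].

## 2. Notation and tools

The symbols $\lesssim$ and $\approx$ hide positive constants that depend only on the dimension and on the fixed cost and domains. A positive function is *flat* on a set if its supremum there is $\lesssim$ its infimum. The *dyadic class* of $t>0$ is $\lfloor\log_2t\rfloor$.

A *rectangle* in $X\times Y$ is a set $A\times B$, and its *size* is $|A|+|B|$. We call elements of $X$ rows and elements of $Y$ columns. A *flat cover* of a positive matrix is a family of rectangles that covers $X\times Y$, on each of which the matrix is flat. Its size is the sum of their sizes.

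Throughout, $\eta\ge2^{-O(L)}$ is an accuracy parameter. All coordinates and potentials have magnitude at most $2^{O(L)}$, as we check in Section 3. A nonnegative quantity of this magnitude, increased by $\eta$, therefore has $O(L)$ possible dyadic classes.

We use the following known results.

**(F1)** A minimum-cost flow in a network with $m$ arcs and integer data bounded by $U$ can be computed deterministically in time $m^{1+o(1)}\log^2U$ [BCK, CKL].

Optimal dual potentials cost one more call. They are the distances in the residual network from a new root, joined to every vertex by an arc of cost zero. To find these distances, send one unit from the root to every vertex at minimum cost, with large capacities. Every arc used is tight for the distance function, so a graph search recovers it.

**(F2)** Fix $r\ge2$ and a family of semialgebraic sets of bounded complexity. Given a finite set $Y$, one can find deterministically in time $O(|Y|)$ a *$(1/r)$-net* $R\subseteq Y$ of size $O(r\log r)$ [Ma]. This means that $R$ meets every set of the family that contains more than $|Y|/r$ points of $Y$.

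**(F3)** For fixed $D$, a polytope in $\mathbb R^D$ defined by $r$ inequalities has a triangulation with $O(r^{\lfloor D/2\rfloor})$ simplices. It can be computed deterministically in time $O(r\log r+r^{\lfloor D/2\rfloor})$ [Cl, Ch].

**(F4)** Suppose that $K$ bivariate functions have bisectors of bounded complexity, and that every $r$ of them have a minimization diagram of complexity $O(r)$. Then their diagram can be computed in expected time $O(K\log^2K)$ [SSH].

## 3. From flat covers to optimal transport

Put $Y=\operatorname{supp}\nu$. A pair $(\phi,\psi)$ is *feasible* if $s(x,y)=c(x,y)-\phi(x)-\psi(y)\ge0$. Its *gap* is
$$G=\mathrm{OT}(c)-\int\phi\,d\mu-\int\psi\,d\nu=\mathrm{OT}(s).$$

A *Harnack partition* is a finite partition of the source, up to $\mu$-null sets, such that $s(\cdot,y)+\eta$ is flat on every piece for every $y\in Y$. Let $X$ contain one point of each piece, carrying the mass of that piece. In the discrete problem, the pieces are single points.

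**Proposition 5.** Suppose we are given a feasible pair with gap $G$, a Harnack partition, and a flat cover of $s+\eta$ on $X\times Y$ of size $m$. In time $O^*(m)$ we can compute a plan $\pi$ and a feasible pair with gap $G'$ such that
$$G'\le(1-1/C)G+3\eta,\qquad \int c\,d\pi\le\mathrm{OT}(c)+C(G+3\eta).$$
Here $C$ is a constant. Each potential changes by at most $\sup s+2\eta$.

*Proof.* Evaluate one entry of each rectangle $Q=A\times B$. This gives a power of two $t_Q$ such that $t_Q\le s(x,y)+\eta\le Ct_Q$ whenever $y\in B$ and $x$ lies in a piece represented in $A$. Let $\tilde s(x,y)$ be the least $t_Q$ over the rectangles that apply to $(x,y)$. Then
$$\tilde s\le s+\eta\le C\tilde s.\tag{1}$$

Build a network on $X\cup Y$ with one extra vertex for each $Q=A\times B$. Add an arc $x\to Q$ of cost $t_Q$ for every $x\in A$, and an arc $Q\to y$ of cost zero for every $y\in B$. Give all arcs a capacity exceeding the total mass. The network has $m$ arcs, and its minimum-cost flow problem is the transport problem for $\tilde s$.

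Suppose first that the masses have a common denominator with $O(L)$ bits. Then (F1) gives an optimal flow. Pairing inflow with outflow at each extra vertex gives an optimal plan for $\tilde s$ with $O(m)$ entries. We also get optimal potentials with $u(x)+v(y)\le\tilde s(x,y)$.

Put $T=\max t_Q$. Shift the potentials so that $\max v=0$. Then replace $u$ by $\min_y(\tilde s-v)$, and afterwards replace $v$ by $\min_x(\tilde s-u)$. Using the network, this takes time $O(m)$. It preserves optimality and ensures $|u|,|v|\le T$.

For general masses, first round both probability vectors to probability vectors with $O(L)$ bits, with total $\ell^1$ error at most $\eta/T$. Optimal potentials can be bounded by $T$, so this changes the optimum by at most $\eta$. It changes the value of $(u,v)$ by at most $\eta$ as well. To repair the plan, scale down overfull rows and columns, and route the remaining mass greedily. That mass is at most $\eta/T$. In either case,
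$$\int u\,d\mu+\int v\,d\nu\ge\mathrm{OT}(\tilde s)-2\eta,\qquad \int\tilde s\,d\pi\le\mathrm{OT}(\tilde s)+2\eta.$$
Here $u$ is constant on each piece, and $\pi$ splits all points of a piece in the same proportions.

By (1), the pair $(\phi+u-\eta,\psi+v)$ is feasible, and $G/C\le\mathrm{OT}(\tilde s)\le G+\eta$. This gives the bound on $G'$. Finally,
$$\int c\,d\pi-\mathrm{OT}(c)=\int s\,d\pi-G\le C\int\tilde s\,d\pi\le C(G+3\eta).\qquad\square$$

**The algorithm.** Let $\eta$ be a power of two. Start with $\psi=0$ and with $\phi$ equal to an integer lower bound for $c$. Apply Proposition 5 repeatedly. In the semi-discrete problem, replace $\phi$ by $\min_jf_j$ before each round. This preserves feasibility and can only decrease the slack and the gap.

After $O(L)$ rounds the gap is $O(\eta)$, and the next round gives an $O(\eta)$-optimal plan. The quantity $\sup s+\eta$ grows by at most a constant factor per round. So all magnitudes remain $2^{O(L)}$.

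Taking $\eta$ to be a small multiple of $\varepsilon$ solves task (A). The next lemma handles task (B).

**Lemma 6.** Suppose that
$$\mu\{|c(\cdot,y_i)-c(\cdot,y_j)-w|\le t\}\le\Gamma t$$
for all $i\ne j$, $w\in\mathbb R$ and $t>0$. If $(\min_jf_j,\psi)$ has gap $G$, then $|\mu(V_i)-\nu_i|^2\le2K\Gamma G$ for every $i$.

*Proof.* The function $\Phi(\psi)=\int\min_jf_j\,d\mu+\sum_j\nu_j\psi_j$ has partial derivatives $\nu_i-\mu(V_i)$. Changing $\psi_i$ by $t$ changes $V_i$ only inside $K-1$ strips, each of mass at most $\Gamma|t|$. Hence $\partial_i\Phi$ is $K\Gamma$-Lipschitz in $\psi_i$. A suitable change of $\psi_i$ therefore increases $\Phi$ by at least $(\partial_i\Phi)^2/(2K\Gamma)$. By weak duality, this increase is at most $G$. $\square$

So task (B) is solved by taking $\eta$ to be a small multiple of $\varepsilon^2/(K\Gamma)$. It remains to construct small flat covers and Harnack partitions.

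## 4. Nonnegative matrices of bounded rank

Consider a family of objects called *tiles*. A tile may *contain* a row, and it may *conflict* with a column. Both relations are semialgebraic of bounded complexity.

The *tiling property with exponent $\alpha\ge1$* is the following. For every nonempty $R\subseteq Y$ one can find, in time depending only on $|R|$, a set of $O(|R|^\alpha)$ tiles that together contain all rows and conflict with no member of $R$.

A rectangle $A\times B$ is *clean* if it comes with a tile that contains all of $A$ and conflicts with no member of $B$.

**Lemma 7.**

(a) Under the tiling property, $X\times Y$ can be partitioned into clean rectangles of total size $O^*(|X|+|Y|^\alpha)$.

(b) Suppose the property also holds with rows and columns exchanged, and put $n=|X|+|Y|$. Then $X\times Y$ can be partitioned into rectangles, each clean in one of the two senses, of total size $O^*(n^{2\alpha/(\alpha+1)})$.

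The running times obey the same bounds.

*Proof.* Fix a large constant $r$. Use (F2) to find a $(1/r)$-net $R$ for the conflict sets of tiles. The tiling property gives at most $t=O((r\log r)^\alpha)$ tiles, each in conflict with at most $|Y|/r$ columns.

Assign every row to one tile containing it. For each tile, output its rows together with the columns not in conflict. What remains is at most $t$ subproblems, with disjoint row sets and at most $|Y|/r$ columns each. This step takes time $O_r(|X|+|Y|)$.

(a) Recurse until no columns remain. Level $l$ costs $O_r(|X|+t^l|Y|/r^l)$, and $l\le\log_r|Y|$. Choose $r$ so large that $t\le r^{\alpha+\delta}$, and sum over $l$.

(b) After one step, split the row sets into groups of size at most $\lceil n/r^\alpha\rceil$. There are still $O((r\log r)^\alpha)$ subproblems. In each, perform the same step and splitting with rows and columns exchanged. If $W(n)$ bounds the work when both sides have size at most $n$, then
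$$W(n)\le O\big((r\log r)^{2\alpha}\big)\,W\big(n/r^{\alpha+1}+1\big)+O_r(n).$$
Subproblems of bounded size are finished by (a). For large $r$ this gives $W(n)=O(n^{2\alpha/(\alpha+1)+\delta})$. $\square$

**Proposition 8.** Fix $D\ge3$ and put $\alpha=\lfloor(D-1)/2\rfloor$. Let $a_x,b_y\in\mathbb R^D$ satisfy $\langle a_x,b_y\rangle\ge0$ for all $(x,y)\in X\times Y$, and put $n=|X|+|Y|$. A flat cover of $\langle a_x,b_y\rangle+\eta$ can be computed with size and time
$$O^*\big(\min\{|X|+|Y|^\alpha,\ n^{2\alpha/(\alpha+1)}\}\big).$$
For $D=4$ this is $O^*(n)$.

*Proof.* A tile is a cone spanned by linearly independent vectors $v_l$ that lie in a common closed orthant and have $\|v_l\|_1=1$. It contains $x$ if it contains $a_x$. It conflicts with $y$ if $\langle v_l,b_y\rangle<0$ for some $l$.

For $R\subseteq Y$, the cone $\{a:\langle a,b_y\rangle\ge0\text{ for all }y\in R\}$ contains every $a_x$, by nonnegativity. Its intersection with an orthant is the cone over a polytope in a $(D-1)$-dimensional affine space, defined by $|R|+D$ inequalities. By (F3), the tiling property holds with exponent $\alpha$. By symmetry it also holds with rows and columns exchanged. Apply Lemma 7.

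Consider a clean rectangle $A\times B$; the exchanged case is symmetric. Write $a_x=\sum_l\lambda_l(x)v_l$ with $\lambda_l(x)\ge0$. Then $\sum_l\lambda_l(x)=\|a_x\|_1$. For $y\in B$ we have $0\le\langle v_l,b_y\rangle\le S$, where $S=2^{O(L)}$. With $\theta=\eta/(DS)$,
$$\langle a_x,b_y\rangle+\eta\ \approx\ \sum_l(\lambda_l(x)+\theta)\langle v_l,b_y\rangle+\eta.\tag{2}$$

Group the rows by the dyadic classes of all the numbers $\lambda_l(x)+\theta$. There are $O(L^D)$ groups. Every term in (2) is nonnegative, so two rows of one group agree up to a constant factor on all of $B$. For each group, choose one row and split $B$ by the dyadic class of the entries of that row. The resulting rectangles are flat, and their total size is $(|A|+|B|)L^{O(1)}$. $\square$

## 5. Quadratic cost

For $c=|x-y|^2$, the slack is an inner product in $\mathbb R^{d+2}$:
$$s(x,y)=\big\langle(|x|^2-\phi(x),\,1,\,x),\ (1,\,|y|^2-\psi(y),\,-2y)\big\rangle.$$
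So Proposition 8 applies with $\alpha=\lceil d/2\rceil$.

**Proof of Theorem 1.** Divide the masses by their total $M\le nU$, and run the algorithm. Each round takes time $O^*(n^{2\alpha/(\alpha+1)})$.

No rounding of masses is needed. In the original units, the final plan is therefore integral, and its cost exceeds the optimum by $O(M\eta)$. Choose $\eta$ so that this excess is less than one. The cost and the optimum are both integers, so they are equal.

All potentials are integer multiples of one power of two comparable to $\eta$. Each tile is determined by $O(1)$ of the vectors $a_x,b_y$. This justifies the claim on bit complexity. $\square$

**Proof of Theorem 2.** The Laguerre diagram in the cube is the projection of the upper boundary of the polytope
$$\{(x,z):x\in[0,1]^d,\ -S\le z\le|y_j|^2-2\langle x,y_j\rangle-\psi_j\ \text{ for all }j\},$$
where $S=2^{O(L)}$ is large enough. By (F3), we can triangulate the diagram into $O(K^\alpha)$ simplices in time $O^*(K^\alpha)$.

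On a simplex contained in $V_i$, every function $s(\cdot,y_j)=f_j-f_i$ is affine and nonnegative. Thus
$$s(x,y_j)=\sum_l\lambda_l(x)\,s(v_l,y_j),$$
where the $v_l$ are the vertices and the $\lambda_l$ are barycentric coordinates. As in (2), cut the simplex according to the dyadic classes of the $\lambda_l+\theta$, for a sufficiently small $\theta=2^{-O(L)}$. This gives a Harnack partition into $O(K^\alpha L^{d+1})$ polytopes with $O(1)$ facets each.

The first bound of Proposition 8 now gives a flat cover of size $O^*(K^\alpha)$. The algorithm therefore solves (A) in the stated time. The strips in Lemma 6 have width at most $t/\sigma$, so we may take $\Gamma\approx\rho/\sigma$. This gives (B). $\square$

## 6. Euclidean cost

**Lemma 9.** Suppose that $|x-y|-\phi(x)-\psi(y)\ge0$ on $X\times Y\subset\mathbb R^d\times\mathbb R^d$, and put $n=|X|+|Y|$. A flat cover of this matrix plus $\eta$ can be computed with size and time $O^*(n^{2-2/(\lfloor d/2\rfloor+2)})$. If $d=2$ and $\phi(x)=|x|$, the bound is $O^*(n)$.

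*Proof.* First consider a difference $a_x-b_y$ of real numbers. Use dyadic intervals of lengths $\eta,2\eta,4\eta,\dots$. If $a_x$ and $b_y$ lie in equal or adjacent intervals of length $\eta$, assign $(x,y)$ to that pair of intervals. Otherwise, take the largest length $\ell$ at which their intervals are neither equal nor adjacent, and assign $(x,y)$ to that pair.

This partitions $X\times Y$ into rectangles, and each row or column belongs to $O(L)$ of them. On each rectangle, either $|a_x-b_y|\le2\eta$, or the sign is constant and $\ell\le|a_x-b_y|\le4\ell$.

Put $e=|x-y|$ and $q=\phi(x)+\psi(y)$, so that $q\le e$. Take the common refinement of these partitions for $q$ and for the $d$ coordinates of $x-y$. Each row or column belongs to $O(L^{d+1})$ of the resulting rectangles. On each of them, $e+\eta$ and $|q|+\eta$ are flat, and one of two cases holds throughout.

*Case $q\le2\eta$.* Then $e-q+\eta\approx e+|q|+\eta$, so the rectangle is already flat.

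*Case $q\ge\eta$.* Then $e\ge\eta$, so $e\approx e_0$ for a number $e_0$. Hence
$$e-q+\eta\approx(e^2-q^2+\eta e_0)/e_0.$$
The matrix
$$e^2-q^2=(|x|^2-\phi(x)^2)+(|y|^2-\psi(y)^2)-2\langle x,y\rangle-2\phi(x)\psi(y)$$
is nonnegative on the rectangle. Apply Proposition 8 with $D=d+3$ and accuracy $\eta e_0$. If $\phi(x)=|x|$, the first term vanishes and we can take $D=d+2$.

Summing over the rectangles proves both bounds. $\square$

In the plane we use one more reduction, which will also serve in Section 7. A *planar tile* is a set $\Delta$ of bounded complexity together with an *owner* $i$. It conflicts with $y_j$ if $f_j<f_i$ somewhere on $\Delta$.

**Lemma 10.** Suppose that a family of planar tiles has the tiling property with exponent 1. Suppose also that on every clean rectangle $A\times B$ with owner $i$, a flat cover of $f_j(x)-f_i(x)+\eta$ can be computed with size and time $O^*(|A|+|B|)$. Then, for every feasible pair $(\phi,\psi)$, a flat cover of $s+\eta$ can be computed with size and time $O^*(|X|+|Y|)$.

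*Proof.* Apply Lemma 7(a). On a clean rectangle,
$$s(x,y_j)=s(x,y_i)+\big(f_j(x)-f_i(x)\big),$$
and both terms are nonnegative. Take the given cover for the second term. Split the rows of each of its rectangles by the dyadic class of $s(x,y_i)+\eta$. $\square$

**Proof of Theorem 3.** The bound for general $d$ follows from Lemma 9 and Section 3.

In the plane, the Laguerre diagram of a set $R$ of sites is an additively weighted Voronoi diagram. It has $O(|R|)$ straight or hyperbolic edges, and each cell is star-shaped about its site [Sr]. Join each site to the vertices of its cell, including those at infinity. This gives $O(|R|)$ planar tiles that conflict with no member of $R$.

On a clean rectangle with owner $i$, translate $y_i$ to the origin. Then
$$f_j(x)-f_i(x)=|x-y_j|-|x|-(\psi_j-\psi_i)\ge0,$$
so the second bound of Lemma 9 applies. Lemma 10 and Section 3 finish the proof. $\square$

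## 7. MTW costs

Assume the hypotheses of Theorem 4. After enlarging them, we may assume that $\Omega_0$ and $\bar\Omega_0$ are semialgebraic. Comparisons between the $f_j$ are semialgebraic in $\psi$, or in $e^\psi$, by (M3).

Write $p_j=p_j(x)=-\nabla_xc(x,y_j)$. By compactness, the maps in (M1) are uniformly bi-Lipschitz. In particular $|p_j-p_i|\approx|y_j-y_i|$. For $i\ne k$, the function $F=(f_i-f_k)/|y_i-y_k|$ satisfies
$$|\nabla F|\approx1,\qquad|\nabla^2F|\lesssim1.\tag{3}$$

Call $x\mapsto-\nabla_yc(x,y_i)$ the *$i$-chart*. An *$i$-segment* is a curve that is a segment in this chart, and an *$i$-convex* set is a set that is convex in it.

### 7.1 Estimates along curves

In this subsection $y_i,y_j,y_k$ may be any points of $\bar\Omega_0$, with any weights. We consider arcs $\gamma$ in $\Omega$ of bounded length, of two types:

* an $i$-segment, with unit speed in the $i$-chart, in which case we put $k=i$;
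* a unit-speed arc of a level curve of $f_i-f_k$, where $k\ne i$.

In both cases $|\dot\gamma|\approx1$ and $|\ddot\gamma|\lesssim1$, by (M1) and (3).

**Lemma 11.** Let $j\notin\{i,k\}$ and $h=(f_j-f_i)\circ\gamma$. At every point of $\gamma$,
$$h''=-\kappa\,\langle p_j-p_i,\,p_j-p_k\rangle+O(|h'|)\quad\text{for some positive }\kappa\approx1.\tag{4}$$
On every parameter interval $J$,
$$|J|\max_J|h'|\lesssim\max_Jh-\min_Jh.\tag{5}$$

*Proof.* Fix a point $x=\gamma(\tau)$, and let $P=-\nabla_xc(x,\bar\Omega)$, a convex set. For $p\in P$, let $H(p)$ be the second derivative at $\tau$ of $c(\gamma,y)-c(\gamma,y_i)$, where $y=y(x,p)$ is held fixed. Thus
$$H(p)=\nabla^2_{xx}c(x,y(x,p))(\dot\gamma,\dot\gamma)-\langle p,\ddot\gamma\rangle+\text{const}.$$
The function $H$ is Lipschitz, $H(p_j)=h''$, and $H(p_i)=H(p_k)=0$. For an $i$-segment we also have $\nabla H(p_i)=0$, because $\nabla_yc(\gamma,y_i)$ is affine in the parameter.

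Let $\Lambda$ be the line through $p_i$ perpendicular to $\dot\gamma$. It contains $p_k$. Let $q$ be the orthogonal projection of $p_j$ onto $\Lambda$. Since $h'=\langle p_i-p_j,\dot\gamma\rangle$, we have $|p_j-q|\approx|h'|$.

The point $p_j$ is at distance $\gtrsim1$ from $\partial P$. So if $q\notin P$, then $|h'|\gtrsim1$ and (4) is trivial. Suppose that $q\in P$. By (M2) and compactness, the second derivative of $H$ along $\Lambda\cap P$ lies between two negative constants. The remainder formula for interpolation at $p_i$ and $p_k$, with a double node if $k=i$, gives
$$H(q)=-\kappa\langle q-p_i,q-p_k\rangle,\qquad\kappa\approx1.$$
Replacing $q$ by $p_j$ changes each side by $O(|h'|)$. This proves (4).

The points $q,p_i,p_k$ are collinear, so
$$|\langle p_j-p_i,p_j-p_k\rangle|=|p_j-p_i|\,|p_j-p_k|+O(|h'|).$$
Put $\beta=|y_j-y_i|\,|y_j-y_k|$. Then (4) gives a constant $A$ such that, all along $\gamma$,
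$$|h''|\le A(\beta+|h'|),\qquad\beta\le A(|h'|+|h''|).$$

Let $M=\max_J|h'|$, and let $\omega$ be the right side of (5). If $\beta\le2AM$, then $|h''|\lesssim M$ on $J$. So $|h'|\ge M/2$ on a subinterval of length $\gtrsim|J|$, and (5) follows.

If $\beta>2AM$, then $|h''|\approx\beta$ throughout $J$, so $\omega\gtrsim\beta|J|^2$. By the mean value theorem, $M\le\omega/|J|+O(\beta|J|)\lesssim\omega/|J|$. $\square$

On an $i$-segment, (4) shows that $h''<0$ wherever $h'=0$. Therefore:

**(P1)** If $h'\le0$ at some point of an $i$-segment, then $h'<0$ at all later points.

In particular $h$ is quasi-concave, so every cell $V_i$ is $i$-convex. This recovers Loeper's theorem. We also need a quantitative form.

**(P2)** Parametrize an $i$-segment affinely by $[0,1]$. If $h\ge0$ on it, then
$$h(\lambda)\gtrsim\lambda h(1)+(1-\lambda)h(0).$$

*Proof.* By symmetry it suffices to show $h(\lambda)\gtrsim\lambda h(1)$. This is clear if $h'\le0$ on $[\lambda,1]$. Otherwise let $M=\max_{[\lambda,1]}h'>0$ be attained at $\tau$. By (P1), $h'>0$ on $[0,\tau]$. By (4), $(\log h')'$ is bounded above there. Hence $h'\gtrsim M$ on $[0,\lambda]$, and so $h(\lambda)\gtrsim\lambda M$. Now use $h(1)\le h(\lambda)+M$. $\square$

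### 7.2 Flat covers

Consider the Laguerre diagram in $\Omega$ of a set $R$ of sites, and discard the cells with empty interior. Each remaining cell is convex in its own chart, so it is a closed topological disc with bounded perimeter. These cells cover $\Omega$ and have disjoint interiors. By Euler's formula, the diagram has $O(|R|)$ vertices and edges. Each edge lies in $\partial\Omega$ or in one curve $\{f_i=f_k\}$.

Cut each cell $V_i$ along the vertical lines of the $i$-chart through its vertices. This gives $O(|R|)$ planar tiles, so the tiling property holds with exponent 1. A tile with owner $i$ is $i$-convex and has $O(1)$ sides. Each side is an $i$-segment or part of an edge.

Let $\Delta$ be such a tile, viewed in the $i$-chart. Choose a point $o$ with
$$o-\tfrac12(\Delta-o)\subseteq\Delta.$$
The centroid of a planar convex body has this property. The condition is semialgebraic, so a suitable $o$ can be found in constant time. Write each $x\in\Delta$ as
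$$x=\lambda(x)\,o+(1-\lambda(x))\,z(x),\qquad z(x)\in\partial\Delta,\quad\lambda(x)\in[0,1].$$
For $x=o$, choose $z(x)$ arbitrarily.

**Lemma 12.** If $g_j=f_j-f_i$ is nonnegative on $\Delta$, then $g_j(o)\approx\max_\Delta g_j$, and
$$g_j(x)\approx\lambda(x)\,g_j(o)+g_j(z(x)).$$

*Proof.* For every $x'\in\Delta$ there is $x''\in\Delta$ with $o=\frac13x'+\frac23x''$. So (P2) gives $g_j(o)\gtrsim g_j(x')$, which is the first claim.

On the segment from $z$ to $o$, (P2) gives $g_j(x)\gtrsim\lambda g_j(o)+(1-\lambda)g_j(z)$. Since $g_j(z)\lesssim g_j(o)$, this is the lower bound. On the same segment, (5) gives $g_j(x)\le g_j(z)+O(\lambda\max_\Delta g_j)$, which is the upper bound. $\square$

Choose $\theta=2^{-O(L)}$ so small that $\theta g_j(o)\le\eta$ for all $j$. Then
$$g_j(x)+\eta\approx(\lambda(x)+\theta)\,g_j(o)+g_j(z(x))+\eta.\tag{6}$$

We can now cover a clean rectangle $A\times B$ with tile $\Delta$. Group the rows by the dyadic class of $\lambda(x)+\theta$. In each group, replace this factor in (6) by a single comparable number. Sort the rows of the group by the position of $z(x)$ along $\partial\Delta$, and build a balanced binary tree on them.

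For each $j$ and each dyadic class, the set of $z\in\partial\Delta$ at which the right side of (6) has that class is a union of $O(1)$ arcs, by (M3). The corresponding rows are the leaves below $O(\log(2|A|))$ tree nodes. For each node and each class, form the rectangle consisting of the rows below the node and the columns that selected it for that class.

These rectangles form a flat cover of $g_j(x)+\eta$, of size $O^*(|A|+|B|)$. By Lemma 10, for every finite $X\subset\Omega$ we can compute a flat cover of $s+\eta$ with size and time $O^*(|X|+K)$.

### 7.3 The Harnack partition

Let $\phi=\min_jf_j$, and compute the full Laguerre diagram by (F4). In view of (6), we must control all the slack functions simultaneously along its edges. The obstacle is an interior local minimum on an edge. We show that each site produces at most one such minimum in the entire diagram.

Let $x$ lie in the relative interior of an edge between $V_i$ and $V_k$. Call $x$ *special for* $y\in\bar\Omega_0$ if $-\nabla_xc(x,y)$ lies in the open segment between $p_i(x)$ and $p_k(x)$.

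**Lemma 13.** If $x$ is special for $y$, then $x$ is the unique minimizer of $c(\cdot,y)-\phi$ on $\Omega$.

*Proof.* Join $x$ to any $x'\ne x$ by a segment in the chart of $y$. At $x$, the gradients of $f_i-c(\cdot,y)$ and $f_k-c(\cdot,y)$ point in opposite directions. So one of these functions, say the first, has nonpositive initial derivative along the segment. By (P1), it is strictly decreasing along the segment. Hence
$$c(x',y)-\phi(x')\ge c(x',y)-f_i(x')>c(x,y)-f_i(x)=c(x,y)-\phi(x).\qquad\square$$

For an edge $E$, let $W_E$ be the set of $y\in\bar\Omega_0$ that have a special point on $E$. These $O(K)$ planar sets have bounded complexity, and they are pairwise disjoint by Lemma 13. A plane sweep locates all the $y_j$ among them in time $O(K\log K)$. This finds all points that are special for some site, and there are at most $K$ of them.

Add these points as vertices, and cut the diagram into $O(K)$ tiles as before. On a tile $\Delta$ with owner $i$, we have $s(\cdot,y_j)=g_j\ge0$ for every $j$.

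Let $\gamma:[0,\ell]\to\partial\Delta$ be a side not contained in $\partial\Omega$, and let $h=g_j\circ\gamma$. This side is of one of the two types in Section 7.1. If $j\in\{i,k\}$, then $h=0$. Otherwise, $h$ has no interior local minimum. On an $i$-segment this follows from (P1). On an edge, $h'=0$ makes $p_i,p_j,p_k$ collinear. Then $h''\ge0$ and (4) put $p_j$ strictly between the other two. The point would be special for $y_j$, but all such points are now vertices.

Consequently, if $h'(\tau)>0$, then $h$ is nondecreasing on $[0,\tau]$. Since $h\ge0$, (5) gives $\tau h'(\tau)\lesssim h(\tau)$. The case $h'(\tau)<0$ is symmetric. We also have $|h'|\lesssim1$. Together these estimates give
$$\big|(\log(h+\eta))'(\tau)\big|\lesssim\frac1{\min(\tau,\ell-\tau)+\eta}.$$

The right side does not depend on $j$. Cut the side at distances comparable to $\eta,2\eta,4\eta,\dots$ from its ends. This gives $O(L)$ subarcs, on each of which every $g_j+\eta$ is flat. The cuts can be made semialgebraically. Indeed, the side has bounded curvature, so after dividing it into $O(1)$ short arcs we may use Euclidean distance in place of arc length.

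Now partition $\Delta\cap\Omega_0$ according to the subarc containing $z(x)$ and the dyadic class of $\lambda(x)+\theta$. A side contained in $\partial\Omega$ counts as a single subarc. For such a side, $x\in\Omega_0$ forces $\lambda(x)\gtrsim1$, so $g_j(x)\approx g_j(o)$ by Lemma 12. For every other subarc, (6) shows that $g_j+\eta$ is flat on the piece.

We have constructed a Harnack partition into $O(KL^2)$ pieces of bounded complexity.

**Proof of Theorem 4.** Sections 7.2 and 7.3 implement each round of the algorithm in expected time $O^*(K)$. This solves (A).

For (B), cover $\Omega_0$ by $O(1)$ small squares contained in $\Omega$. By (3), on each square one partial derivative of $f_i-f_j$ has absolute value $\gtrsim\sigma$. By Fubini's theorem, Lemma 6 applies with $\Gamma\approx\rho/\sigma$. $\square$

## 8. Scope

The planar bounds are optimal up to the factors hidden in $O^*$. They depend on the logarithm of the numerical data, so the algorithms are not strongly polynomial. They rely on (F1), and we make no claim about practical speed. Theorem 3 gives high accuracy but does not decide exact comparisons between sums of square roots. Compared with [Ki], Theorem 4 additionally assumes dimension two, semialgebraic data, and supports in the interiors of the domains.
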